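\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\U}{\mathsf{U}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Random Unitary Representations\\ with Prescribed Local Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
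We study a random flat unitary connection of rank $n$ on a punctured surface. The holonomy around each puncture lies in a given conjugacy class, and the law is the symplectic volume. We find the large $n$ limit of the expected value of every Wilson loop for arbitrary conjugacy classes in positive genus, and in genus zero for classes whose spectra have rotational symmetry of hyperbolic type. The limit is a free product on a planar cover of the surface, extended by zero. Outside one degenerate case on the torus, we also prove that unnormalized traces have bounded fluctuations and that operator norms have no outliers. In particular, random unitary representations of a cocompact Fuchsian group with torsion, such as a triangle group, converge strongly to the regular representation.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $g\geq0$ and $k\geq1$, and mark points $p_1,\dots,p_k$ on a closed oriented surface $\Sigma$ of genus $g$. Write $\F$ for the free group on $a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_k$. The punctured surface has fundamental group
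\[
\Pi=\F/\langle\!\langle R\rangle\!\rangle,\qquad R=[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_k .
\]
Let $\CC=(\CC_1,\dots,\CC_k)$ be conjugacy classes in $\U(n)$, with diagonal representatives $D_j$. The irreducible representations $\rho:\Pi\to\U(n)$ with $\rho(c_j)\in\CC_j$, taken up to conjugation, form a symplectic manifold $\M(\CC)$ of finite volume. Mehta and Seshadri \cite{MS} identified it with a moduli space of stable parabolic bundles. If it is non-empty, we write $\PP_\CC$ and $\E_\CC$ for probability and expectation under the normalized symplectic volume.

We ask how the Wilson loops $\tr\rho(\gamma)$ behave as $n\to\infty$. Here and below $\tr=\frac1n\Tr$. For closed surfaces of genus at least two, Magee \cite{M1,M2} and Dahlqvist \cite{Dah} showed that the limit is the trace of the regular representation. With punctures the answer must depend on $k$ probability measures on the circle. To our knowledge the existence of a limit has remained open, even when the $\CC_j$ have fixed finite orders and $\rho$ is a representation of a Fuchsian group.

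To state the hypotheses, attach an integer $m_j\geq1$ to each $p_j$ and put
\[
\Gamma=\Pi/\langle\!\langle c_1^{m_1},\dots,c_k^{m_k}\rangle\!\rangle,\qquad \kappa=2g-2+\sum_j\Big(1-\frac1{m_j}\Big).
\]
Fix also an integer $r\geq0$ and $\theta\in(0,1)$. We call $\CC$ \emph{admissible} if $\prod_j\det D_j=1$ and one of the following holds.
\begin{itemize}
\item[(A)] $\kappa>0$, and for each $j$ one can delete at most $r$ eigenvalues of $D_j$ so that the remaining multiset is invariant under multiplication by $e^{2\pi i/m_j}$.
\item[(B)] $g=1$, every $m_j=1$, and $|\tr D_j|\leq\theta$ for some $j$.
\end{itemize}
The symmetry condition is empty when $m_j=1$. So for $g\geq2$ only the determinant condition remains, and this is necessary for $\M(\CC)$ to be non-empty.

We next describe the limit. In both cases $\Sigma=\widetilde\Sigma/\Gamma$, where $\widetilde\Sigma$ is the hyperbolic or Euclidean plane and the quotient map has order $m_j$ above $p_j$. The kernel of $\Pi\to\Gamma$ is the fundamental group of $\widetilde\Sigma$ punctured above the $p_j$. A \emph{lasso} in this punctured plane follows a simple arc from the base point towards a puncture, circles it once, and returns. Above $p_j$ we orient it to be conjugate to $c_j^{m_j}$. Lassos are \emph{disjoint} if they surround different punctures and their arcs meet only at the base point. There is a unique trace (normalized positive definite class function) $\tau_\CC$ on $\Pi$ such that
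\begin{itemize}
\item $\tau_\CC(\gamma)=0$ if $\gamma$ is non-trivial in $\Gamma$;
\item disjoint lassos are freely independent, and the law of a lasso above $p_j$ is the empirical spectral measure of $D_j^{m_j}$.
\end{itemize}
For example, if $g\geq1$ and $m_1=1$ then $\tau_\CC([c_1,a_1])=|\tr D_1|^2$.

We call an element of $\Pi$ or $\F$ \emph{elliptic} if its image in $\Gamma$ is non-trivial and of finite order. All estimates in the next two theorems are uniform over admissible tuples.

\begin{thm}\label{thm:traces}
For $n$ sufficiently large and every admissible $\CC$, the space $\M(\CC)$ is non-empty, and for all $\gamma\in\Pi$ and $p\geq1$
\[
\E_\CC\big|\Tr\rho(\gamma)-n\tau_\CC(\gamma)\big|^p\ll_{\gamma,p}1 .
\]
If $\gamma$ is not elliptic, then $\E_\CC\Tr\rho(\gamma)=n\tau_\CC(\gamma)+O_\gamma(n^{-1})$.
\end{thm}

For $x\in\C[\Pi]$, let $\|x\|_\CC$ be the operator norm of $x$ in the GNS representation of $\tau_\CC$.

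\begin{thm}\label{thm:norms}
For $n$ sufficiently large, $\CC$ admissible, $x\in\C[\Pi]$ and $\epsilon>0$,
\[
\PP_\CC\big[\,\|\rho(x)\|>\|x\|_\CC+\epsilon\,\big]\ll_{x,\epsilon}n^{-1}.
\]
\end{thm}

The first corollary settles the question in positive genus.

\begin{cor}\label{cor:genus}
Let $g\geq1$. For each $n$ let $\CC$ be any tuple with $\M(\CC)\neq\emptyset$, and suppose that the spectral measure of $D_j$ converges weakly to $\mu_j$. Then $\E_\CC\tr\rho(\gamma)\to\tau(\gamma)$ for all $\gamma\in\Pi$, where $\tau$ is built as above from the $\mu_j$, with all $m_j=1$. Unless $g=1$ and every $\mu_j$ is a point mass, $\tr\rho(\gamma)\to\tau(\gamma)$ almost surely.
\end{cor}

Now suppose that $\kappa>0$ and all $m_j\geq2$, so $\Gamma$ is an arbitrary cocompact Fuchsian group with torsion. Its irreducible unitary representations of dimension $n$ form a finite union of spaces $\M(\CC)$. Let $\rho_n$ be sampled from the normalized symplectic volume on the union of those of largest dimension.

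\begin{cor}\label{cor:fuchsian}
The representations $\rho_n$ converge strongly in probability to the regular representation. That is, $\|\rho_n(x)\|\to\|x\|_{C^*_r(\Gamma)}$ in probability for every $x\in\C[\Gamma]$. For every $\epsilon>0$, with probability tending to one, the Laplacian on $\mathbb H^2/\Gamma$ twisted by $\rho_n$ has no spectrum below $\frac14-\epsilon$.
\end{cor}

We do not treat general conjugacy classes in genus zero.

The proofs begin with an expansion of $\E_\CC$ over the irreducible characters of $\SU(n)$, which we group by a size called the level. In \S\ref{sec:large} we bound the contribution of high levels, with the loss of a power of $n$. In \S\ref{sec:level} we give level $N$ the weight $t^N$. The resulting formal series satisfies an exact loop equation, and free lassos on $\widetilde\Sigma$ solve its leading part. This identifies the contribution of each level. In \S\ref{sec:total} we remove the lost power of $n$ and sum over levels. For this we reproduce the moments of $\CC$ in much smaller ranks and use Markov's inequality for polynomials.

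\subsection{Related works I: Random representations}

For free groups with Haar distributed generators, convergence of traces is due to Voiculescu \cite{V91} and strong convergence to Collins and Male \cite{CM}. For closed surface groups, Magee proved that expected traces have an asymptotic expansion \cite{M1} and found its leading term \cite{M2}. We use two techniques from \cite{M1}. One is the truncation of the character expansion at finitely many rational families. The other is branching to a subgroup $\U(n-O(1))$, with the number of branches controlled by dimension estimates as in Guralnick, Larsen and Manack \cite{GLM}.

Liebeck and Shalev \cite{LS} counted homomorphisms from Fuchsian groups to symmetric groups by means of a character bound of Fomin and Lulov \cite{FL}. Lemma \ref{lem:char} is a unitary analog of that bound. In case (B), and only there, we rely on a recent character bound of Avni, Glazer, Keevash and Lifshitz \cite{AGKL}.

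The use of Markov's inequality to control norms is the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}. Magee, Puder and van Handel \cite{MPvH} applied it to permutation representations of surface groups.

\subsection{Related works II: Master fields}

The symplectic volume is the zero area limit of the two-dimensional Yang--Mills measure \cite{Wit}, whose large $n$ limit is called the master field. Free lassos describe the master field on the plane \cite{Lev}, and C\'ebron, Dahlqvist and Gabriel \cite{CDG} used their braid invariance to construct more general planar fields. Dahlqvist and Lemoine \cite{DL} conjectured that the master field of a closed surface is that of its universal cover, extended by zero. They proved this for the torus, and Dahlqvist \cite{Dah} proved it in genus at least two. Theorem \ref{thm:traces} gives a description of this kind for flat connections with boundary conditions.

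The arguments of \cite{M2,Dah} bound Euler characteristics of surfaces built from shortest words. We use instead Schwinger--Dyson equations of the type studied for unitary matrix models in \cite{CGM}. The interpretation of rational characters as Wick products, which we need in Lemma \ref{lem:kernel}, appears in \cite{Dah}, where it is traced to Gross and Taylor.

\subsubsection*{Notation}

We write $f\ll h$ or $f=O(h)$ if $|f|\leq Ch$. Implied constants, the positive constants $c$ and $C$, and the meaning of ``$n$ large'' may depend on $g,k,m_j,r,\theta$. They never depend on $\CC$. A \emph{trace polynomial of length at most $q$} is a linear combination $F$ of products $\tr w_1\cdots\tr w_l$, where the $w_i\in\F$ have total word length at most $q$. We write $\|F\|$ for the sum of the absolute values of its coefficients.

\section{Background}

\subsection{Representations of $\SU(n)$}

Irreducible representations of $\U(n)$ are indexed by integer vectors $\lambda_1\geq\dots\geq\lambda_n$. We write $\lambda(u)$ for the representing matrix, $\chi_\lambda$ for the character and $d_\lambda$ for the dimension. Those of $\SU(n)$ are indexed by the differences $x_i=\lambda_i-\lambda_{i+1}$, $1\leq i<n$. Weyl's dimension formula reads
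\begin{equation}\label{eq:weyl}
\log d_\lambda=\sum_{h=1}^{n-1}\Phi(h),\qquad \Phi(h)=\sum_{i=1}^{n-h}\log\Big(1+\frac{x_i+\dots+x_{i+h-1}}h\Big).
\end{equation}
The variable $x_i$ occurs in $\min(i,n-i,h,n-h)$ terms of $\Phi(h)$. The \emph{level} of $\lambda$ is
\[
\lev\lambda=\sum_i\min(i,n-i)\,x_i .
\]
For $N<n/2$, the representations of level $N$ are the $[\mu,\nu]=(\mu_1,\mu_2,\dots,0,\dots,-\nu_2,-\nu_1)$, where $\mu,\nu$ are partitions with $|\mu|+|\nu|=N$.

Koike's formula \cite{Koi} is $\chi_{[\mu,\nu]}(u)=\sum_\zeta(-1)^{|\zeta|}s_{\mu/\zeta}(u)s_{\nu/\zeta'}(u^{-1})$. Regard Schur functions as polynomials in the power sums $P_j=\Tr u^j$, $j\neq0$. By the dual Cauchy identity the formula becomes
\begin{equation}\label{eq:koike}
\chi_{[\mu,\nu]}=\W\big[s_\mu(P_1,P_2,\dots)\,s_\nu(P_{-1},P_{-2},\dots)\big],\qquad \W=\exp\Big(-\sum_{j\geq1}j\,\partial_{P_j}\partial_{P_{-j}}\Big).
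\end{equation}

\subsection{The Weingarten calculus}\label{sec:wg}

Let $p\leq n$. The Haar integral of a product of $p$ entries of $u\in\U(n)$ and $p$ entries of $\bar u$ is a sum of values of the Weingarten function, taken over the matchings of equal row indices and of equal column indices \cite{CS}. Each value is a linear combination, with coefficients independent of $n$, of functions $\prod_{i=1}^p(n+h_i)^{-1}$ with integers $|h_i|<p$. If the numbers of entries of $u$ and $\bar u$ differ, the integral is zero.

\subsection{The symplectic volume}

Let $\X=\U(n)^{2g}\times\prod_j\CC_j$, with its invariant probability measure $dx$. The group $G=\mathsf{PU}(n)$ acts by conjugation. When $\prod\det D_j=1$, the word $R$ defines a map $\X\to\SU(n)$, which is a group-valued moment map \cite{AMM}. We need two standard facts. They are usually stated for $\SU(n)$, and the present case follows by rescaling the generators.
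\begin{itemize}
\item[(S1)] At irreducible points of $R^{-1}(1)$, the map $R$ is a submersion and $G$ acts freely. The measure that $dx$ induces on this locus by the coarea formula descends to a constant multiple of the symplectic volume on $\M(\CC)$ \cite{Wit,AMW}.
\item[(S2)] Near $R^{-1}(1)$, the map $\log R$ is an ordinary moment map \cite{AMM}, so the local normal form applies \cite{SL}. If $\rho\in R^{-1}(1)$ has stabilizer $H$, a neighborhood of its orbit is modeled on $G\times_H(\mathfrak h^\perp\times V_0\times V_1)$, with
\[
\log R[u,\xi,v_0,v_1]=\mathrm{Ad}_u\big(\xi+\phi(v_1)\big).
\]
Here $\phi:V_1\to\mathfrak h$ is homogeneous quadratic, and $V_0$ parametrizes the nearby points of $R^{-1}(1)/G$ with the same orbit type as $\rho$.
\end{itemize}

\subsection{Free lassos}\label{sec:lassos}

Puncture $\Sigma$ at one more point $p_0$, so that its fundamental group becomes $\F$ and $R$ surrounds $p_0$. Then $\NN=\ker(\F\to\Gamma)$ is the fundamental group of $\widetilde\Sigma$ punctured above $p_0,\dots,p_k$. Let $t\in[0,1]$. To punctures above $p_0$ assign the law on the circle with moments $t^{|l|}$, $l\in\Z$. To those above $p_j$, $j\geq1$, assign the spectral measure of $D_j^{m_j}$.

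Any finite disjoint family of lassos can be completed to one with a lasso for each puncture of a large disc. Such a family freely generates the fundamental group of the punctured disc, and we give this group the free product trace with the assigned laws. By Artin's description of the braid group, two such bases are related by an overall conjugation and moves $(x,y)\mapsto(y,y^{-1}xy)$ or their inverses. These preserve freeness and the individual laws, so the trace does not depend on the basis; compare \cite{CDG}.

Exhausting the plane by discs gives a trace on $\NN$. It is invariant under conjugation by $\F$, since this action is induced by homeomorphisms that preserve the assigned laws. Hence its extension by zero is a trace $\tau_t$ on $\F$. For fixed $w$, the value $\tau_t(w)$ is a fixed polynomial in $t$ and finitely many of the numbers $\tr D_j^{m_jl}$, $l\in\Z$. At $t=1$ the lassos above $p_0$ act as the identity, so $\tau_1$ descends to $\Pi$. This constructs $\tau_\CC$.

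\section{The contribution from large dimensional representations}\label{sec:large}

\subsection{Statement of main sectional result}

For a conjugation invariant polynomial function $F$ on $\X$ put
\[
\Lambda_N(F)=\sum_{\lambda\in\widehat{\SU(n)},\ \lev\lambda=N}d_\lambda\int_\X F\,\chi_\lambda(R)\,dx,\qquad \Lambda(F)=\sum_{N\geq0}\Lambda_N(F).
\]

\begin{thm}\label{thm:fourier}
Let $n$ be large, $\CC$ admissible, and $F$ a trace polynomial of length at most $q$.
\begin{enumerate}
\item For $0\leq N\leq\sqrt n$,
\begin{equation}\label{eq:tail}
\sum_{N'\geq N}|\Lambda_{N'}(F)|\ll\|F\|\,n^{2q}e^{-cN}.
\end{equation}
\item We have $1\ll\Lambda(1)\ll1$, the space $\M(\CC)$ is non-empty, and $\E_\CC F=\Lambda(F)/\Lambda(1)$.
\end{enumerate}
Neither the constants nor the lower bound on $n$ depend on $F$ or $q$.
\end{thm}

\subsection{Preliminary estimates}

Put $S=\sum_ix_i$. Every $x_i$ occurs in $\Phi(h)$, so $\Phi(h)\geq\log(1+S/h)\geq\Phi(n-1)$. Hence
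\begin{equation}\label{eq:dimS}
\log d_\lambda\geq(n-1)\Phi(n-1)\geq(n-1)\log(1+S/n).
\end{equation}
Applying concavity of the logarithm in \eqref{eq:weyl}, as in \cite{GLM}, and keeping the occurrences of $x_i$ with $h\leq\min(i,n-i)$ gives
\begin{equation}\label{eq:glm}
d_\lambda\geq\prod_i(1+x_i)^{\min(i,n-i)}.
\end{equation}

\begin{lem}\label{lem:zeta}
For fixed $s>0$, $n$ large in terms of $s$, and $0\leq N\leq\sqrt n$,
\[
\sum_{\lev\lambda\geq N}d_\lambda^{-s/\log n}\ll_se^{-csN}.
\]
\end{lem}

\begin{proof}
We first show that $d_\lambda\geq n^{cN}$ if $\lev\lambda\geq N\geq1$. The dimension increases with each $x_i$. If some $x_i\geq1$ has $\min(i,n-i)>N$, then $d_\lambda\geq\binom nN\geq n^{N/2}$. Otherwise we can decrease the $x_i$ until the level lies in $[N,2N]$. Then $S\leq2N$, and $\log(1+y)\geq y\log2$ on $[0,1]$ gives $\Phi(h)\geq N\log2/h$ for $2N\leq h\leq n/2$. Summing over $h$ proves the bound.

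After halving $s$, it therefore suffices to treat $N=0$. There are $e^{O(\sqrt l)}$ representations of each level $l\leq\sqrt n$, so these levels contribute $O_s(1)$. For the others, put $\sigma=s/(3\log n)$ and $I=\{i:\min(i,n-i)\leq\log^3n\}$. Bound the three factors $d_\lambda^{-\sigma}$ by the first paragraph, by \eqref{eq:glm}, and by \eqref{eq:dimS}. The contribution is at most
\[
e^{-cs\sqrt n}\prod_{i\notin I}\sum_{x\geq0}(1+x)^{-\sigma\log^3n}\ \prod_{i\in I}\sum_{x\geq0}\Big(1+\frac xn\Big)^{-\sigma(n-1)/|I|}\ll_se^{-cs\sqrt n}(n+1)^{|I|},
\]
which tends to zero.
\end{proof}

\begin{lem}\label{lem:char}
Suppose that the spectrum of $D\in\U(n)$ is invariant under $e^{2\pi i/m}$ after deleting at most $r$ eigenvalues. Then for all $\lambda$ and $n$ large,
\[
|\chi_\lambda(D)|\leq d_\lambda^{\,1/m+O(1/\log n)}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: the terms $\Phi(h)$.} Let $\omega_h=(n-h)/h$. We claim that $\Phi(h)/\omega_h$ is non-decreasing in $h$. It is the mean over $i$ of $A_i^h=h\log(1+(x_i+\dots+x_{i+h-1})/h)$. Since $h\log(1+y/h)$ increases in both $h$ and $y$, we have $A_i^{h+1}\geq\max(A_i^h,A_{i+1}^h)$. So the $A_i^{h+1}$ dominate the $A_i^h$ with a smallest term removed, which proves the claim.

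Write $\Phi(h)=\omega_h\sum_{a\leq h}\psi_a$ with $\psi_a\geq0$, and let $\Omega_a=\sum_{h\geq a}\omega_h$. Then $\log d_\lambda=\sum_a\psi_a\Omega_a$. As $\omega_h$ decreases,
\[
\sum_{m\mid h}\Phi(h)\leq\sum_a\psi_a\Big(\frac{\Omega_a}m+\omega_a\Big).
\]
For $a\leq n-\log n$ we have $\Omega_a\gg\omega_a\log n$: use the terms $h\leq n/2$ if $a\leq\sqrt n$, and the terms $h\leq a+\frac12\log n$ otherwise. For larger $a$ we have $\omega_a\leq2n^{-1}\log n$, while $\sum_a\psi_a=(n-1)\Phi(n-1)\leq\log d_\lambda$. Consequently
\begin{equation}\label{eq:phi}
\sum_{m\mid h}\Phi(h)\leq\Big(\frac1m+\frac C{\log n}\Big)\log d_\lambda,\qquad \Phi(1)=\psi_1\omega_1\leq\frac{C\log d_\lambda}{\log n}.
\end{equation}

\emph{Step 2: no eigenvalues are deleted.} Let $\ell_i=\lambda_i+n-i$. We recall Littlewood's factorization; see \cite{Pra}. A discrete Fourier transform on each orbit of eigenvalues splits the numerator of Weyl's character formula into blocks, one for each residue of the $\ell_i$ modulo $m$. So $\chi_\lambda(D)=0$ unless each residue occurs $n/m$ times. In that case it is, up to sign, a product of $m$ characters of $\U(n/m)$. Bounding these by their dimensions gives
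\[
|\chi_\lambda(D)|\leq\prod_{i<j,\ \ell_i\equiv\ell_j}(\ell_i-\ell_j)\Big/\prod_{m\mid h}h^{n-h}.
\]

Fix a multiple $h$ of $m$, and consider the $n-h$ pairs $i<j$ that are $h/m$ steps apart in their residue class. Their first indices are distinct, and so are their second indices. List these as $i_1<i_2<\cdots$ and $j_1<j_2<\cdots$. For $a>a'>b>b'$ we have $(a-b)(a'-b')\geq(a-b')(a'-b)$. So re-pairing $i_l$ with $j_l$ does not decrease the product of the differences. Since $i_l\geq l$ and $j_l\leq l+h$, this product is at most $\prod_l(\ell_l-\ell_{l+h})=h^{n-h}e^{\Phi(h)}$. Now apply the first part of \eqref{eq:phi}.

\emph{Step 3: the general case.} The restriction of $\lambda$ to $\U(n-1)\times\U(1)$ has $\prod_i(1+x_i)=e^{\Phi(1)}$ irreducible constituents, each of dimension at most $d_\lambda$. By \eqref{eq:phi}, deleting one eigenvalue therefore costs a factor $d_\lambda^{C/\log n}$. We do this at most $r$ times and apply Step 2.
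\end{proof}

In case (B) we use the following result instead.

\begin{thm}[{\cite[Thm. 1.3(2)]{AGKL}}]\label{thm:agkl}
There is an absolute $c>0$ such that for $n$ large, $D\in\SU(n)$, $T=\max(1,|\Tr D|)$ and all $\lambda$,
\[
|\chi_\lambda(D)|\leq d_\lambda^{\,1-c\log(n/T)/\log n}.
\]
\end{thm}

Multiplying by a scalar extends this to $D\in\U(n)$.

\subsection{The contribution from a single representation}

\begin{lem}\label{lem:single}
Suppose that $|\chi_\lambda(D_j)|\leq d_\lambda^{1-\beta_j}$ for all $\lambda$, where $0\leq\beta_j\leq1$. If $f$ is a monomial of degree at most $q$ in the matrix entries on $\X$ and their conjugates, then
\[
d_\lambda\Big|\int_\X f\,\chi_\lambda(R)\,dx\Big|\leq n^q\,d_\lambda^{\,2-2g-\sum\beta_j}.
\]
\end{lem}

\begin{proof}
Write $d=d_\lambda$ and let $W$ be the space of $\lambda$. The monomial is a product of one factor for each generator. A factor of degree $q'$ is a matrix coefficient, between unit vectors, of a unitary representation $U$ of dimension $n^{q'}$. The operator $\int f\,\lambda(R)\,dx$ is a product of one operator for each puncture and one for each handle. We bound their norms.

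The average of $U\otimes W$ over $\CC_j$ acts on an irreducible constituent $\lambda'$ by the scalar $\chi_{\lambda'}(D_j)/d_{\lambda'}$. As $W$ occurs in $U^*\otimes\lambda'$, we have $d_{\lambda'}\geq d/\dim U$. So the operator for this puncture has norm at most $d^{-\beta_j}\dim U$.

For a handle $(a,b)$ with factors $f_a,f_b$, take an orthonormal basis $T_s$ of the invariant vectors in $U\otimes\mathrm{End}(W)$. Each $T_s$ is an intertwiner $W\to U\otimes W$. Hence there are at most $\dim U$ of them, and $T_s^*T_s=d^{-1}$ by Schur's lemma. Projecting onto the invariants gives
\[
\int f_a(a)\,\lambda(a)_{ij}\,\lambda(a^{-1})_{i'j'}\,da=\sum_s(A_s)_{ij'}\overline{(B_s)_{ji'}} .
\]
Here $A_s$ and $B_s$ are contractions of $T_s$ with unit vectors of $U$, so their operator norms are at most $d^{-1/2}$. The same holds for $b$, with $U',A'_{s'},B'_{s'}$. Using both formulas,
\[
\iint f_a(a)f_b(b)\,\lambda([a,b])\,da\,db=\sum_{s,s'}A_s\,(B'_{s'})^*B_s^*\,A'_{s'} ,
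\]
which has norm at most $d^{-2}\dim U\dim U'$. Multiply these bounds, and bound the trace by $d$ times the norm.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fourier}}

In case (A), Lemma \ref{lem:char} makes the exponent in Lemma \ref{lem:single} at most $-\kappa/2$. In case (B), Theorem \ref{thm:agkl} makes it at most $-c/\log n$. A product of traces of total length at most $q$ expands into at most $n^q$ monomials. So Part 1 follows from Lemma \ref{lem:zeta}.

In case (A) these bounds give $\Lambda(1)=1+O(n^{-\kappa/4})$, as $d_\lambda\geq n$ for non-trivial $\lambda$. In case (B), $\Lambda(1)=\sum_\lambda\prod_j(\chi_\lambda(D_j)/d_\lambda)$. Let $y=\prod_j\tr D_j$, so $|y|\leq\theta$. By \eqref{eq:koike}, the term of a fixed $[\mu,\nu]$ is $y^{|\mu|}\bar y^{|\nu|}+o(1)$. Together with \eqref{eq:tail} this gives $\Lambda(1)=\prod_{l\geq1}|1-y^l|^{-2}+o(1)$. In both cases $1\ll\Lambda(1)\ll1$.

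For any invariant polynomial $F$, the image of $F\,dx$ under $R$ has a uniformly convergent character expansion. It thus has a continuous density, whose value at $1$ is $\Lambda(F)$. Let $B_\epsilon$ be the $\epsilon$-ball around $1$ in $\SU(n)$. It follows that the invariant measures $\mathrm{vol}(B_\epsilon)^{-1}\mathbf 1\{R\in B_\epsilon\}\,dx$ converge weakly to a measure on $R^{-1}(1)$ representing $\Lambda$. By (S1), it remains to show that this measure gives no mass to reducible representations.

\emph{A dimension count.} Let $n_{j\zeta}(\sigma)$ be the multiplicity of the eigenvalue $\zeta$ in $\sigma(c_j)$. The form
\[
E(\sigma,\sigma')=(2g-2+k)\dim\sigma\dim\sigma'-\sum_{j,\zeta}n_{j\zeta}(\sigma)\,n_{j\zeta}(\sigma')
\]
is additive in each variable. By (S1), the moduli space through an irreducible $\sigma$ has dimension $E(\sigma,\sigma)+2$. We claim that $E(\sigma,\sigma')\gg n$ whenever $\sigma\oplus\sigma'\in R^{-1}(1)$, with dimensions $1\leq p\leq p'$.

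In case (A), fix $j$ and put $\alpha_\zeta=n_{j\zeta}(\sigma)$. Let $s_\zeta$ be the multiplicities in the symmetric part of $D_j$. The sum over $\zeta$ in $E$ is at most $rp+\sum_\zeta\alpha_\zeta(s_\zeta-\alpha_\zeta)$. On an orbit $O$ of $m_j$ eigenvalues, with $A=\sum_O\alpha_\zeta$, Cauchy--Schwarz gives
\[
\sum_O\alpha_\zeta(s_\zeta-\alpha_\zeta)\leq\frac A{m_j}\Big(\sum_Os_\zeta-A\Big)\leq\frac{Ap'}{m_j}.
\]
Hence $E(\sigma,\sigma')\geq\kappa pp'-krp\gg n$.

In case (B), choose $j$ with $|\tr D_j|\leq\theta$. Then $E(\sigma,\sigma')$ is at least the number of pairs of unequal eigenvalues, one from $\sigma(c_j)$ and one from $\sigma'(c_j)$. If no pair is equal, this number is $pp'\geq n/2$. If some pair has common value $\zeta$, every eigenvalue different from $\zeta$ forms an unequal pair with one of its two members. There are at least $(1-\theta)n/2$ such eigenvalues. This proves the claim.

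\emph{The reducible strata are null.} Let $\rho=\sigma_1\oplus\dots\oplus\sigma_l$, with $l\geq2$ irreducible summands. In (S2), $V_0$ parametrizes deformations of the distinct summands, so $\dim V_0\leq\sum_i(E(\sigma_i,\sigma_i)+2)$. Also $\dim\X-2\dim G=E(\rho,\rho)+2$. Therefore
\[
\dim V_1-2\dim H=E(\rho,\rho)+2-\dim V_0\geq2+\sum_i\big(E(\sigma_i,\rho\ominus\sigma_i)-2\big)>0 .
\]
Work in a relatively compact piece of the local model containing $|v_1|\leq1$, after rescaling. The mass of $\{|v_1|<\delta\}$ is at most a constant times
\[
\limsup_{\epsilon\to0}\ \epsilon^{-\dim H}\,\mathrm{vol}\{v_1:|v_1|<\delta,\ |\phi(v_1)|<\epsilon\}.
\]
This is finite for $\delta=1$ because the density of $R$ is bounded. By homogeneity of $\phi$ it scales as $\delta^{\dim V_1-2\dim H}$. So $\{v_1=0\}$ is null. Countably many such sets cover the reducible locus. \qed

\section{The contribution from a single level}\label{sec:level}

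\subsection{Statement of main sectional result and setup}

Consider the formal series
\[
\K_t=\sum_{\mu,\nu}t^{|\mu|+|\nu|}d_{[\mu,\nu]}\chi_{[\mu,\nu]} .
\]
Using \eqref{eq:koike}, we regard its coefficients as polynomials in $n$ and the $P_j$. Put $\langle F\rangle=\int_\X F\,\K_t(R)\,dx\in\C[[t]]$. If $F$ does not involve $t$ and $N<n/2$, the coefficient of $t^N$ is $\Lambda_N(F)$. Define the centered trace
\[
Y(w)=\Tr w-n\tau_t(w),
\]
and extend it linearly to $\C[\F]$.

\begin{thm}\label{thm:formal}
Let $n\to\infty$ through admissible tuples. For fixed $w_1,\dots,w_l\in\F$, each coefficient of $\langle Y(w_1)\cdots Y(w_l)\rangle$ is bounded. If $w$ is not elliptic, each coefficient of $\langle Y(w)\rangle$ is $O(n^{-1})$. The constants depend on the words and on the power of $t$.
\end{thm}

We realize $\F$ as the fundamental group of a graph $X\subset\Sigma$. It has loops $a_i,b_i$ at a base vertex $o$. For each $j$ it has an edge $u_j$ leaving $o$, followed by a loop $\delta_j$ around $p_j$, so that $c_j=u_j\delta_ju_j^{-1}$. The remaining face contains $p_0$ and has boundary $R$. The measure $dx$ is obtained by placing $D_j$ on $\delta_j$ and independent Haar unitaries on the other edges. In this section $|w|$ is the length of the cyclically reduced edge loop representing $w$.

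Let $e$ be one of $a_i^{\pm1},b_i^{\pm1},u_j$. Summing over the occurrences of $e^{\pm1}$ in a loop $w$ at $o$, define
\[
\partial_ew=\sum_{w=\alpha e\beta}\alpha\otimes e\beta-\sum_{w=\alpha e^{-1}\beta}\alpha e^{-1}\otimes\beta,\qquad
\DD_ew=\sum_{w=\alpha e\beta}e\beta\alpha-\sum_{w=\alpha e^{-1}\beta}\beta\alpha e^{-1}.
\]
The map $\partial_e$ is a derivation. The loop $R$ contains $e$ and $e^{-1}$ once each. Let $R_+$ be its rotation that begins with $e$, and $R_-$ its rotation that ends with $e^{-1}$. For $j\neq0$,
\begin{equation}\label{eq:DR}
\DD_eR^j=|j|\,S_j,\qquad S_j=\sgn(j)\,(R_+^j-R_-^j).
\end{equation}

\subsection{A differential equation for the kernel}

\begin{lem}\label{lem:kernel}
For $j\neq0$ let $\vartheta_j=t^{2|j|}/(1-t^{2|j|})$. Then
\[
|j|\,\partial_{P_j}\K_t=\Big(nt^{|j|}-\vartheta_j\big(P_{-j}-nt^{|j|}\big)\Big)\K_t .
\]
\end{lem}

\begin{proof}
By \eqref{eq:koike} and Cauchy's identity, we obtain $\K_t$ from $\exp(\sum_{j\neq0}t^{|j|}P_jP'_j/|j|)$ by applying $\W$ in both sets of variables and setting every $P'_j=n$. Thus $\K_t=\W J$, where
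\[
J=\exp\sum_{j\geq1}\frac{nt^j(P_j+P_{-j})-t^{2j}P_jP_{-j}}j .
\]
We have $|j|\partial_{P_j}J=(nt^{|j|}-t^{2|j|}P_{-j})J$ and $\W P_{-j}=(P_{-j}-|j|\partial_{P_j})\W$. Hence
\[
|j|(1-t^{2|j|})\,\partial_{P_j}\K_t=(nt^{|j|}-t^{2|j|}P_{-j})\K_t,
\]
which rearranges to the statement.
\end{proof}

\subsection{The planar loop equation}

The next lemma is a form of Voiculescu's observation that conjugate variables are unchanged by adjoining a free algebra \cite{V99}.

\begin{lem}\label{lem:conj}
Let $\tau$ be a free product trace on $H_1*H_2$. Let $\partial$ be a derivation that vanishes on $H_2$ and maps $H_1$ into $\C[H_1]^{\otimes2}$, and let $\xi\in\ell^1(H_1)$. If $(\tau\otimes\tau)(\partial w)+\tau(w\xi)=0$ for $w\in H_1$, then this holds for all $w\in H_1*H_2$.
\end{lem}

\begin{proof}
Taking $w=1$ shows that $\tau(\xi)=0$. By linearity we may take $w=y_0x_1y_1\cdots x_ly_l$, with $x_i\in\C[H_1]$ and $y_i\in\C[H_2]$, where all factors except $y_0$ and $y_l$ have trace zero. By freeness both terms vanish unless $l=1$. For $l=1$ their sum is $\tau(y_0)\tau(y_1)$ times the same expression for $x_1$.
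\end{proof}

\begin{lem}\label{lem:planar}
For $e$ as above and $w\in\F$, we have in $\C[[t]]$
\begin{equation}\label{eq:planar}
(\tau_t\otimes\tau_t)(\partial_ew)+\sum_{j\neq0}t^{|j|}\tau_t(wS_j)=0 .
\end{equation}
\end{lem}

\begin{proof}
It suffices to prove this for real $t\in[0,1)$. Indeed $|\tau_t|\leq1$ there, so the terms with $|j|>N$ sum to $O(t^{N+1})$ as $t\to0$. Put $\xi(x)=\sum_{j\geq1}t^j(x^j-x^{-j})$. The second term of \eqref{eq:planar} is $\tau_t(w\xi(R_+))-\tau_t(w\xi(R_-))$.

Suppose first that $x$ is a unitary with moments $t^{|l|}$, and let $\partial x=1\otimes x$. Summing geometric series gives
\begin{equation}\label{eq:onevar}
(\tau\otimes\tau)(\partial x^l)=l\,t^{|l|}=-\tau(x^l\xi(x)),\qquad l\in\Z .
\end{equation}

If $w\notin\NN$, every term of \eqref{eq:planar} vanishes. Let $w\in\NN$, and lift it to a loop at the base point $\tilde o$ in the preimage of $X$ in $\widetilde\Sigma$. A term of $\partial_ew$ contributes only if both factors lie in $\NN$. This means that the corresponding edge of the lifted loop is the lift $\tilde e$ of $e$ that starts at $\tilde o$. So we may replace $\partial_e$ by the derivation $\partial_{\tilde e}$ of $\C[\NN]$ that sums only over traversals of $\tilde e$.

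The loops $R_\pm$ bound the faces on the two sides of $\tilde e$, so they are lassos above $p_0$. These faces differ by the deck transformation given by the loop in $\Sigma$ dual to $e$. For $e=a_i^{\pm1},b_i^{\pm1}$ this loop is non-trivial in $H_1(\Sigma)$, hence in $\Gamma$. For $e=u_j$ it is conjugate to $c_j^{\pm1}$. So the faces coincide only if $e=u_j$ and $m_j=1$.

\emph{Distinct faces.} The lassos $R_+$ and $R_-$ are disjoint. Complete them to a basis for a large disc, using lassos that avoid the arc dual to $\tilde e$. Then $\partial_{\tilde e}$ vanishes on the other lassos, and
\[
\partial_{\tilde e}R_+=1\otimes R_+,\qquad \partial_{\tilde e}R_-^{-1}=1\otimes R_-^{-1}.
\]
So $\partial_{\tilde e}$ is the sum of two derivations to which \eqref{eq:onevar} and Lemma \ref{lem:conj} apply. Since $\xi(R_-^{-1})=-\xi(R_-)$, we obtain \eqref{eq:planar}.

\emph{Equal faces.} Now $R_+=c_jh$ and $R_-=hc_j$, where $h$ avoids $e$. The dual arc is a loop enclosing only the puncture of $c_j$. Complete the disjoint lassos $c_j,R_+$ to a basis by lassos outside this loop. Replacing $R_+$ by $R_-=c_j^{-1}R_+c_j$ gives another freely independent basis. Define three derivations, each vanishing on the remaining members of its basis:
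\[
\partial_0c_j=1\otimes c_j-c_j\otimes1,\qquad \partial_+R_+=1\otimes R_+,\qquad \partial_-R_-=1\otimes R_- .
\]
The first two use the first basis and the third uses the second. We have $\partial_{\tilde e}R_+=1\otimes R_+-c_j\otimes h$ and $\partial_-R_+=c_j\otimes h$. Hence $\partial_{\tilde e}=\partial_0+\partial_+-\partial_-$. Lemma \ref{lem:conj} applies to the three terms with $\xi$ equal to $0$, $\xi(R_+)$ and $\xi(R_-)$. This gives \eqref{eq:planar}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:formal}}

Write $w=w_1$ and $F=\prod_{i\geq2}Y(w_i)$, and let $F_i$ be this product with $Y(w_i)$ omitted. Let $E_{ab}$ be a matrix unit. Differentiate $w_{ab}F\K_t(R)$ along $e\mapsto e+\epsilon E_{ab}e$, using the complexified invariant vector field, and sum over $a,b$. The result has Haar integral zero. Since $\tau_t(R^j)=t^{|j|}$, equation \eqref{eq:DR} and Lemma \ref{lem:kernel} give
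\[
\big\langle(\Tr\otimes\Tr)(\partial_ew)F\big\rangle+\sum_{j\neq0}\big\langle(nt^{|j|}-\vartheta_jY(R^{-j}))\Tr(wS_j)F\big\rangle+\sum_{i\geq2}\big\langle\Tr(w\DD_ew_i)F_i\big\rangle=0 .
\]
Substitute $\Tr=n\tau_t+Y$. The terms carrying $n^2$ cancel by Lemma \ref{lem:planar}. Dividing by $n$ leaves
\begin{equation}\label{eq:loop}
\begin{aligned}
&\big\langle(\tau_t\otimes Y+Y\otimes\tau_t)(\partial_ew)F\big\rangle+\sum_{i\geq2}\tau_t(w\DD_ew_i)\langle F_i\rangle\\
&\qquad+\sum_{j\neq0}\big\langle\big(t^{|j|}Y(wS_j)-\vartheta_j\tau_t(wS_j)Y(R^{-j})\big)F\big\rangle\\
&=-\frac1n\Big\langle(Y\otimes Y)(\partial_ew)F+\sum_{i\geq2}Y(w\DD_ew_i)F_i-\sum_{j\neq0}\vartheta_jY(R^{-j})Y(wS_j)F\Big\rangle .
\end{aligned}
\end{equation}

Let $B(N,L)$ be the largest modulus of a coefficient of order at most $N$ in $\langle\prod Y(w_i)\rangle$. The maximum is over the finitely many families of non-trivial loops with $\sum|w_i|\leq L$. We have $B(-1,L)=0$, and $B(N,0)\ll1$ by \eqref{eq:tail}. Note that $Y(1)=0$.

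If $w$ is conjugate to $c_j^l$, then $Y(w)$ is a constant. It is zero if $m_j\mid l$, and has modulus at most $r$ otherwise. Any other cyclically reduced loop can be rotated to begin with an edge $e$ as above. Then $\partial_ew$ is $1\otimes w$ plus terms $\pm\alpha\otimes\beta$, where $w=\alpha\beta$ is a division into two non-empty paths. The term $1\otimes w$ contributes $\langle Y(w)F\rangle$ to the left side of \eqref{eq:loop}. All terms indexed by $j$ are divisible by $t^{|j|}$. So in either case
\[
B(N,L)\ll_{N,L}B(N,L-1)+B(N-1,L+2N|R|)+n^{-1}B(N,L).
\]
For large $n$ the last term can be absorbed. Induction on $N$, and then on $L$, proves the first statement.

For the second, take $F=1$. The coefficients of the right side of \eqref{eq:loop} are now known to be $O(n^{-1})$. On the left, $\tau_t(\alpha)Y(\beta)$ vanishes unless $\alpha\in\NN$, and then $\beta$ has the same image in $\Gamma$ as $w$. The same holds with $\alpha,\beta$ exchanged. The loops $wR_\pm^j$ also have this image, and $R^{-j}$ has trivial image. So if $w$ is not elliptic, the left side involves only loops that are not elliptic. Among powers of the $c_j$, these have $Y=0$. The same induction completes the proof. \qed

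\section{The total contribution from all levels}\label{sec:total}

\subsection{Statement of main sectional result}

Fix an admissible tuple $\CC$ of large rank $n$. We say that a trace polynomial is \emph{centered of order $s$} if it is a multiple of $\prod_{i=1}^s(\tr w_i-\tau_\CC(w_i))$. A linear combination of terms $\tr w-\tau_\CC(w)$, with no $w$ elliptic, is also said to be centered of order $2$.

\begin{thm}\label{thm:total}
Let $F$ be centered of order $s$ and of length at most $q$, where $q\geq1$. Suppose that $\|F\|\leq3^q$ and that $|F|\leq1$ on all tuples of unitary matrices of every rank. Then
\[
|\E_\CC F|\ll_sq^{O_s(1)}\,n^{-s}.
\]
\end{thm}

\subsection{Changing the rank}

An \emph{$(\eta,K)$-model} of $\CC$ is an admissible tuple $\CC'$, of some rank $n'$, such that for $1\leq l\leq K$
\begin{equation}\label{eq:model}
\Tr (D_j')^l=\begin{cases}(1-\eta)\,n'\tr D_j^l& m_j\mid l,\\ \Tr D_j^l& m_j\nmid l.\end{cases}
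\end{equation}
The tuple $\CC$ is a $(0,K)$-model of itself. Let $M$ be the least common multiple of the $m_j$.

\begin{lem}\label{lem:model}
If $0<\eta\leq1$, $n'\geq CK^3/\eta$ and $n'\equiv n\pmod M$, then $\CC$ has an $(\eta,K)$-model of rank $n'$.
\end{lem}

\begin{proof}
Fix $j$ and write $m=m_j$. Let $D^0$ be the block of deleted eigenvalues of $D_j$, which is empty in case (B). We form $D_j'$ from $D^0$ and all $m$th roots of $J=(n'-\dim D^0)/m$ points $y_i$ on the circle. The second line of \eqref{eq:model} is then automatic. It suffices to arrange
\[
\sum_iy_i^l=A\tr D_j^{ml}-m^{-1}\Tr(D^0)^{ml}\quad(1\leq l\leq K),\qquad A=(1-\eta)n'/m,
\]
with $\prod y_i$ prescribed so that $\det D'_j=1$. In case (B) the bound $|\tr D_j'|\leq\theta$ is then inherited.

By Carath\'eodory's theorem, the numbers $\tr D_j^{ml}$, $l\leq K$, are the moments of a probability measure with at most $2K+1$ atoms. Multiply its weights by $A$ and round down. This gives at most $A$ points. It remains to realize power sums $s_l=O(K)$ using the other $J'\geq J-A$ points.

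Choose a positive integer $T=O(K^2)$ with $\sum_l|s_l|\leq T/2$. The degree $K$ Taylor polynomial of $\exp(-\sum_ls_lz^l/(Tl))$ has no zero in the closed unit disc, because its non-constant coefficients have total modulus at most $e^{1/2}-1$. Let $Q$ be its $T$th power. If $C$ is large then $J'>KT+K$. For $|\omega|=1$ put
\[
P(z)=Q(z)+\omega z^{J'}\,\overline{Q(1/\bar z)} .
\]
The second summand divided by the first is a Blaschke product of degree $J'$. So $P=\prod_{i=1}^{J'}(1-y_iz)$ with $|y_i|=1$. Moreover $P\equiv\exp(-\sum s_lz^l/l)$ modulo $z^{K+1}$, so the $y_i$ have power sums $s_l$. Their product is $(-1)^{J'}\omega$, which we may choose freely.
\end{proof}

For a trace polynomial $F$ of length at most $q$, let $K_N=q+(4g+k)N$. Put
\[
Q_K(z)=\prod_{i=1}^K(1-i^2z^2)^{(2g+k)K}.
\]

\begin{lem}\label{lem:rational}
There is a rational function $f_N(\eta,z)$, linear in $F$, such that $\Lambda_N(F)=f_N(\eta,1/n')$ for every $(\eta,K_N)$-model of rank $n'>2K_N$. For $K\geq K_N$, the function $Q_Kf_N$ is a polynomial of degree $O(K^2)$ in each variable.
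\end{lem}

\begin{proof}
By \eqref{eq:koike}, the integrand of $\Lambda_N(F)$ is a linear combination of products of traces of words of total length at most $K_N$. The coefficients are Laurent polynomials in $n'$ with exponents $O(K)$. Integrate the $2g+k$ Haar matrices as in \S\ref{sec:wg}. Each resulting term is a product of one Weingarten function per matrix and $O(K)$ factors $n'$ or $\Tr(D_j')^l$, with $|l|\leq K_N$. Substitute \eqref{eq:model}, its complex conjugate, and $n'=1/z$. This defines $f_N$, and shows that $Q_Kf_N$ is a polynomial in $\eta$ and a Laurent polynomial in $z$, with exponents $O(K^2)$.

For fixed $\eta>0$ there are models of arbitrarily large rank. On these $\Lambda_N(F)$ is bounded, by Theorem \ref{thm:formal} and $\tr=\tau_t+Y/n'$. So no negative powers of $z$ occur.
\end{proof}

\begin{lem}\label{lem:markov}
Let $P(\eta,z)$ have degree at most $\Delta\geq1$ in each variable, and let $n_1\geq4M\Delta^2$. Suppose that $|P(\eta,1/n')|\leq1$ for $\eta\in[1/(4\Delta^2),1]$ and all $n'\geq n_1$ in some residue class modulo $M$. Then for all $i\geq0$,
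\[
|\partial_z^iP(0,z)|\leq4(2n_1\Delta^2)^i\qquad(0\leq z\leq1/n_1).
\]
\end{lem}

\begin{proof}
Markov's inequality says that on an interval of length $L$, a polynomial of degree at most $\Delta$ satisfies $\sup|p'|\leq2\Delta^2L^{-1}\sup|p|$. So $\sup|p|$ is at most twice the supremum over any subset that comes within $L/(4\Delta^2)$ of every point. Apply this first to $\eta\in[0,1]$. Then apply it to $z\in[0,1/n_1]$, where the points $1/n'$ come within $M/n_1^2$ of every point. Finally apply Markov's inequality $i$ times.
\end{proof}

\subsection{Proof of Theorem \ref{thm:total}}

Let $n_1(K)=CK^7$, with $C$ large. Lemma \ref{lem:model} then supplies $(\eta,K)$-models at all the points needed in Lemma \ref{lem:markov}, for the degrees $\Delta=O(K^2)$ that occur below. On $[0,1/n_1(K)]$ we have $0<Q_K\leq1$. Also $1/Q_K$ is bounded on a complex disc of radius $cK^{-2}$, so its $i$th derivative on that interval is $O_i(K^{2i})$. Put $N_0=C_sq^2$, with $C_s$ a large integer. We may assume $n\geq n_1(K_{N_0})$, since otherwise the theorem follows from $|F|\leq1$.

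\emph{Step 1: high levels.} Let $N>N_0$ and $K=K_N$. By \eqref{eq:tail} applied to the models, the polynomial $P=z^{2q}Q_Kf_N$ is $O(3^qe^{-cN})$ at the points in Lemma \ref{lem:markov}. By Taylor's formula with integral remainder, the $i$th derivative of $P/z^{2q}$ is bounded by the supremum of the $(2q+i)$th derivative of $P$. For $i\leq s$ and $0\leq z\leq1/n_1(K)$ we obtain
\begin{equation}\label{eq:high}
|\partial_z^if_N(0,z)|\ll_s(CK^{11})^{2q+s}e^{-cN}\ll_se^{-cN/2}.
\end{equation}

Let $N_1\geq N_0$ be the largest $N$ with $n_1(K_N)\leq n$. Then $N_1$ is comparable to $n^{1/7}$. For $N\leq N_1$ we have $\Lambda_N(F)=f_N(0,1/n)$. For the remaining levels, \eqref{eq:tail} gives
\begin{equation}\label{eq:veryhigh}
\sum_{N>N_1}|\Lambda_N(F)|\ll3^qn^{2q}e^{-cN_1}\ll e^{-cN_1/2}\ll_sn^{-s}.
\end{equation}

\emph{Step 2: low levels.} Step 1 shows that $\sum_{N>N_0}|\Lambda_N(F)|\ll_s1$. As $|F|\leq1$, Theorem \ref{thm:fourier} then gives $\sum_{N\leq N_0}\Lambda_N(F)\ll_s1$. We have not yet used that $F$ is centered. So this bound holds for every admissible tuple of rank at least $n_1(K_{N_0})$, and in particular for the models of $\CC$. Apply Lemma \ref{lem:markov} to $Q_K\sum_{N\leq N_0}f_N$ with $K=K_{N_0}$. This gives
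\begin{equation}\label{eq:low}
\Big|\partial_z^s\sum_{N\leq N_0}f_N(0,z)\Big|\ll_sq^{O_s(1)}\qquad(0\leq z\leq1/n).
\end{equation}

\emph{Step 3: the expansion.} Let $\alpha_i(F)=\frac1{i!}\sum_{N\geq0}\partial_z^if_N(0,0)$. By \eqref{eq:high} this series converges absolutely for every trace polynomial, and it is linear in $F$. Apply Taylor's theorem to the levels $N\leq N_1$, using \eqref{eq:high} and \eqref{eq:low}. The levels $N>N_1$ contribute $O_s(n^{-s})$ to both sides below, by \eqref{eq:high} and \eqref{eq:veryhigh}. Hence
\[
\Lambda(F)=\sum_{i<s}\alpha_i(F)\,n^{-i}+O_s\big(q^{O_s(1)}n^{-s}\big).
\]

\emph{Step 4: the coefficients vanish.} Let $\tau_t^\eta(w)$ be obtained from the polynomial $\tau_t(w)$ by multiplying each $\tr D_j^{m_jl}$, $l\neq0$, by $1-\eta$. It is the value of $\tau_t(w)$ for every $(\eta,K)$-model, once $K$ is large in terms of $w$. Replace $\tau_\CC$ by $\tau_t^\eta$ in the definition of $F$. This gives a finite sum $\sum_lt^lF_l^\eta$, polynomial in $\eta$, with $\sum_lF_l^0=F$.

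Fix $N$ and $\eta>0$, and let $n'\to\infty$ through $(\eta,K)$-models with $K$ large and fixed. Theorem \ref{thm:formal} says that
\[
\sum_{l\leq N}\Lambda_{N-l}(F_l^\eta)=O\big((n')^{-s}\big).
\]
So the Taylor coefficients of order less than $s$ of the corresponding rational function vanish at $z=0$. They are polynomials in $\eta$, so they also vanish at $\eta=0$. Summing over $N$ gives $\alpha_i(F)=0$ for $i<s$. Dividing by $\Lambda(1)\gg1$ finishes the proof. \qed

\subsection{Proofs of Theorems \ref{thm:traces} and \ref{thm:norms}}

\begin{proof}[Proof of Theorem \ref{thm:traces}]
Non-emptiness is part of Theorem \ref{thm:fourier}. Let $w\in\F$ represent $\gamma$. For an integer $p\geq1$, the function $4^{-p}|\tr w-\tau_\CC(w)|^{2p}$ is centered of order $2p$, because conjugating a factor replaces $w$ by $w^{-1}$. If $w$ is not elliptic, $\frac12(\tr w-\tau_\CC(w))$ is centered of order $2$. Apply Theorem \ref{thm:total} to both. Other exponents follow from H\"older's inequality.
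\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norms}]
By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup of finite index $I$. Its preimage $\Pi_0$ in $\Pi$ contains no elliptic element.

First let $x\in\C[\Pi_0]$ be self-adjoint, scaled so that $\|x\|_{\ell^1}\leq1$. Lift it to a self-adjoint element of $\C[\F]$ with the same bound. Let $T_q$ be the $q$th Chebyshev polynomial. Then $T_q(x)$ has $\ell^1$ norm at most $3^q$, and norm at most $1$ in every unitary representation. Theorem \ref{thm:total} gives
\[
\big|\E_\CC\tr T_q(\rho(x))-\tau_\CC(T_q(x))\big|\ll_xq^{C}n^{-2}.
\]
Choose a smooth $h\geq0$ with $h(y)=0$ for $|y|\leq\|x\|_\CC$ and $h(y)=1$ for $|y|\geq\|x\|_\CC+\epsilon$. We can take its derivatives of each order to be bounded in terms of $\epsilon$. Its Chebyshev coefficients on $[-1,1]$ are then $O_\epsilon(q^{-C-2})$. Since $\tau_\CC(h(x))=0$, summing over $q$ gives
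\[
\PP_\CC\big[\|\rho(x)\|\geq\|x\|_\CC+\epsilon\big]\leq n\,\E_\CC\tr h(\rho(x))\ll_{x,\epsilon}n^{-1}.
\]
Applying this to $x^*x$ proves the theorem for all $x\in\C[\Pi_0]$.

For $x\in\C[\Pi]$, write $(x^*x)^p=\sum_{i=1}^Iy_i\gamma_i$, with $y_i\in\C[\Pi_0]$ and $\gamma_i$ coset representatives. As $\tau_\CC$ vanishes outside $\Pi_0$, its GNS space is an orthogonal sum over the cosets. The operator $y_i\gamma_i$ keeps one block of $(x^*x)^p$ in each row and column. So $\|y_i\|_\CC\leq\|x\|_\CC^{2p}$. For any $\delta>0$, outside an event of probability $O_{x,p,\delta}(n^{-1})$, we therefore have
\[
\|\rho(x)\|^{2p}\leq\sum_i\|\rho(y_i)\|\leq I\big(\|x\|_\CC^{2p}+\delta\big).
\]
Choose $p$ large and then $\delta$ small, in terms of $\epsilon$ and $\|x\|_{\ell^1}$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:genus}]
If $g\geq2$, the tuples satisfy (A). If $g=1$ and some $\mu_j$ is not a point mass, they eventually satisfy (B) for a fixed $\theta$. The value $\tau_\CC(\gamma)$ is a polynomial in the moments, so it tends to $\tau(\gamma)$. Theorem \ref{thm:traces} and the Borel--Cantelli lemma give both conclusions.

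Suppose that $g=1$ and each $\mu_j$ is the point mass at some $z_j$. Multiplying $\rho$ by a character of $\Gamma=\Z^2$ preserves the symplectic volume. So $\E_\CC\tr\rho(\gamma)=0$ if $\gamma$ is non-trivial in $\Gamma$. Otherwise $\gamma$ is a product of conjugates of the $c_j^{\pm1}$. Since $\rho(c_j)-z_j\to0$ in normalized Hilbert--Schmidt norm, $\tr\rho(\gamma)$ tends to the corresponding product of the $z_j^{\pm1}$. This is $\tau(\gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fuchsian}]
Let $n_{j\zeta}$ be the multiplicity in $D_j$ of the $m_j$th root of unity $\zeta$. A non-empty $\M(\CC)$ has dimension
\[
2+\kappa n^2-\sum_{j,\zeta}(n_{j\zeta}-n/m_j)^2 .
\]
Take $2\lfloor n/(2m_j)\rfloor$ copies of each root and fill the remaining places with $1$. This tuple is admissible with $r=2\max m_j$, so its moduli space is non-empty for large $n$. Hence $n_{j\zeta}=n/m_j+O(1)$ for every $\M(\CC)$ of largest dimension. These tuples are all admissible with one value of $r$, depending only on $\Gamma$.

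As $D_j^{m_j}=1$, the trace $\tau_\CC$ is the regular trace of $\Gamma$. Theorem \ref{thm:norms} gives the upper bound on $\|\rho_n(x)\|$. The lower bound follows from Theorem \ref{thm:traces} and $\|\rho_n(x)\|^{2p}\geq\tr\rho_n((x^*x)^p)$, on letting $p\to\infty$.

For the last statement we use the argument of \cite{HMN}. On a fundamental domain, the twisted heat operator at time one is $\sum_\gamma A_\gamma\otimes\rho_n(\gamma)$. The $A_\gamma$ are fixed compact operators with summable norms. So this is uniformly approximated by finite sums with matrix coefficients, to which strong convergence extends. In the regular representation the operator is the heat operator of $\mathbb H^2$, whose norm is $e^{-1/4}$.
\end{proof}

\end{document}
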